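\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf The Structure of Unbounded Homogeneous\medskip\\
Domains and of Their Envelopes of Holomorphy}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}\small\sl
We determine the envelope of holomorphy of every domain in complex space on which a Lie group acts transitively. It is the product of a bounded homogeneous domain and a Stein manifold that is homogeneous under a complex Lie group outside a set of codimension at least two. The original domain is an open orbit in this product. More generally, the holomorphic and meromorphic functions on an arbitrary homogeneous complex manifold all come from the product of a bounded homogeneous domain and a homogeneous space of a complex Lie group. No assumption is made on the group, on the boundary, or on pseudoconvexity.
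\end{quotation}

\setcounter{section}{-1}
\section{Introduction}

Throughout this paper a connected complex manifold is called homogeneous if a real Lie group acts on it transitively by biholomorphisms. Two classes of such manifolds have a well-developed theory. The first consists of the bounded homogeneous domains. Their study began with \'E.~Cartan \cite{C}, and Vinberg, Gindikin and Pyatetskii-Shapiro realised them as Siegel domains (see \cite{P-S}). By a theorem of Nakajima \cite{N}, they are exactly the Kobayashi-hyperbolic homogeneous manifolds. The second class consists of the homogeneous spaces of complex Lie groups (see \cite{A}).

Many homogeneous domains belong to neither class and are not products of members of the two. Examples are the domains in $\CC^4$ with Levi-indefinite boundary found by Eastwood and Isaev \cite{EI}, those in the subsequent papers \cite{EEI}, \cite{EMS}, and many of the rational homogeneous domains of Penney \cite{Pe}. As is stressed in \cite{EI}, the classification problem for unbounded domains is very difficult. Homogeneous manifolds have been listed in dimensions two \cite{OR} and three \cite{W2}, and there is a structure theorem for those with an invariant K\"ahler metric \cite{DN}. A general homogeneous domain, however, carries no invariant metric and is not pseudoconvex.

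We show that, for the purposes of function theory, the two classical classes account for everything. Every homogeneous domain is an open orbit in a product $D\times Z$, where $D$ is a bounded homogeneous domain and $Z$ is a homogeneous space of a complex Lie group, and all its holomorphic functions extend to $D\times Z$. Thus every unbounded homogeneous domain arises from such a product by deleting a closed invariant set that is removable for holomorphic functions. The factor $D$ is a biholomorphic invariant, and a bounded realisation exists precisely when $Z$ is a point.

The closest earlier results concern special groups or special domains. For tubes over affinely homogeneous bases, which is the setting of \cite{EI}, the envelope is given by Bochner's theorem \cite{B}, and our result extends that description to all homogeneous domains. For complex Lie groups the holomorphic reduction was introduced in \cite{GH}, and its structure in the pseudoconvex case was found in \cite{GMO}, \cite{G2}. For flag domains, pseudoconcavity was established in \cite{HHL}. The extension of real group actions to complex ones is studied in \cite{F}, \cite{AFR}, \cite{CIT}. We are not aware of an earlier result that covers arbitrary real groups.

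Our proof does not use the structure theory of the group. We replace the manifold by an open double coset spread over the complexified group and pass to the envelope of holomorphy of this coset. The left-invariant vector fields that become complete on the envelope form a subalgebra. The main point is that the quotient by this subalgebra is hyperbolic. Several ingredients are borrowed: the plurisubharmonicity of escape times is due to Forstneri\v c \cite{F}, the foliation by common null directions of plurisubharmonic functions goes back to Hirschowitz \cite{H} (see also \cite{GMO}), and the normaliser fibration is that of Tits \cite{T}.

In Section~\ref{results} we state the theorem for domains and derive it from a theorem on arbitrary homogeneous manifolds, which is proved in Section~\ref{proof}. Section~\ref{cons} contains consequences and examples. We do not list the open orbits that can occur in a given product $D\times Z$, and we determine the degeneracy of the Kobayashi pseudodistance of the domain itself only under an additional hypothesis.

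\section{The Envelope of a Homogeneous Domain}\label{results}

In what follows a point counts as a bounded homogeneous domain.

\begin{theorem}\label{domains}\sl
Let $X$ be a homogeneous domain in $\CC^n$ or, more generally, in a Stein manifold. Then the envelope of holomorphy of $X$ is biholomorphic to $D\times\overline Z$, where

\smallskip
\noindent (i) $D$ is a bounded homogeneous domain;

\smallskip
\noindent (ii) $\overline Z$ is a Stein manifold on which a connected complex Lie group acts holomorphically with an open orbit $Z$, and $\overline Z\setminus Z$ is an analytic set of codimension at least two.

\smallskip
\noindent The domain $X$ lies in $D\times Z$ and is an open orbit of a Lie group of automorphisms of $D\times Z$ that permute the fibres over $D$.
\end{theorem}

This is a consequence of the following theorem, in which $X$ need not have any non-constant holomorphic functions.

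\begin{theorem}\label{general}\sl
Let a connected, simply connected real Lie group $G$ act transitively by biholomorphisms on a complex manifold $X$. Then there exist a bounded homogeneous domain $D$, a connected complex Lie group $P$, a closed complex subgroup $M\subset P$, an action of $G$ on $D\times Z$, where $Z:=P/M$, of the form
\begin{equation}\label{action}
g(t,z)=\bigl(gt,\;c(g,t)z\bigr),\qquad c(g,t)\in P\ \hbox{holomorphic in $t$},
\end{equation}
and an equivariant holomorphic submersion $\Phi=(\pi,\sigma):X\to D\times Z$ with $\pi(X)=D$, such that

\smallskip
\noindent (i) every holomorphic function on $X$ is the pull-back of a unique holomorphic function on $D\times Z$;

\smallskip
\noindent (ii) every meromorphic map from $X$ to a compact K\"ahler manifold, in particular every meromorphic function, is the pull-back of a unique meromorphic map defined on $D\times Z$.

\smallskip
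\noindent If only (i) is required, $M$ can be chosen so that $D\times Z$ is holomorphically separable.
\end{theorem}

If $X$ is holomorphically separable, then $\Phi$ is injective by (i). Being a submersion, it is then a biholomorphism onto an open $G$-orbit.

We recall the facts about envelopes that we need. Let $Y$ be a connected Riemann domain over a Stein manifold $B$. By \cite{R} there are a Stein Riemann domain $E$ over $B$, the envelope of holomorphy of $Y$, and a holomorphic map $\alpha:Y\to E$ over $B$ such that $\alpha^*:\OO(E)\to\OO(Y)$ is bijective. By the open mapping theorem $\alpha^*$ is an isomorphism of Fr\'echet spaces. Since Stein manifolds embed as closed submanifolds of complex space, we obtain the following two properties.
\begin{itemize}
\item[(E1)] For any complex manifold $S$, every holomorphic map from $S\times Y$ to a Stein manifold extends to $S\times E$.
\item[(E2)] Every automorphism of $Y$ extends uniquely to an automorphism of $E$, and a continuous action of a Lie group on $Y$ by automorphisms extends to a continuous action on $E$.
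\end{itemize}
We also use the theorem of Ivashkovich \cite{I}, in the form for Riemann domains that it takes in combination with \cite{DG}.
\begin{itemize}
\item[(E3)] Every meromorphic map from $Y$ to a compact K\"ahler manifold extends meromorphically to $E$.
\end{itemize}

Let us deduce the first theorem from the second.\medskip

\noindent{\bf Proof of Theorem \ref{domains}:} We replace the transitive group by the universal cover of its identity component and apply Theorem~\ref{general}, choosing $M$ so that $\widehat X:=D\times Z$ is holomorphically separable. Then $X$ is an open orbit in $\widehat X$.

Let $E_X$ be the envelope of $X$, embedded as a closed submanifold of some $\CC^m$. The inclusion $X\to E_X$ extends to a holomorphic map $\beta:\widehat X\to\CC^m$, which takes values in $E_X$ by the identity theorem. The map $\beta^*:\OO(E_X)\to\OO(\widehat X)$ is bijective, so $\beta$ is injective. Since the dimensions agree, we may regard $\widehat X$ as a domain in $E_X$. It has the same holomorphic functions as $E_X$, and hence (E1) holds for the pair $\widehat X\subset E_X$.

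A bounded homogeneous domain is Stein. Therefore the projection $\widehat X\to D$ and the map $(s,(t,z))\mapsto(s,z)$ extend to holomorphic maps
$$
\widehat\pi:E_X\to D,\qquad r:D\times E_X\to E_X.
$$
By the identity theorem they satisfy
$$
\widehat\pi(r(s,e))=s,\qquad r(s,r(s',e))=r(s,e),\qquad r(\widehat\pi(e),e)=e.
$$
In particular $\widehat\pi$ has a holomorphic section through every point, so it is a submersion. Fix $t_0\in D$ and set $\overline Z:=\widehat\pi^{-1}(t_0)$. This is a closed submanifold of $E_X$, hence Stein. The map $e\mapsto(\widehat\pi(e),r(t_0,e))$ is a biholomorphism of $E_X$ onto $D\times\overline Z$, with inverse $r|_{D\times\overline Z}$, and it is the identity on $D\times Z$.

The action of $P$ on the second factor of $\widehat X$ extends to $E_X$ by (E1), and preserves $\overline Z$. The points of $\overline Z$ whose $P$-orbit is not open form a proper analytic subset. The complement of this subset is connected, so it is the single orbit $Z$. If $\overline Z\setminus Z$ had a component of codimension one, the complement of that component would be Stein. It would then carry a holomorphic function that does not extend to $\overline Z$, which contradicts $\OO(\widehat X)=\OO(E_X)$.

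The theorem is proved.\qed

\section{Proof of Theorem \ref{general}}\label{proof}

Fix $o\in X$ and let $H\subset G$ be its isotropy subgroup. Let $\fg$ be the Lie algebra of $G$ and $\fg^{\CC}$ its complexification. Denote by $G^{\CC}$ the simply connected complex Lie group with Lie algebra $\fg^{\CC}$, and by $\iota:G\to G^{\CC}$ the natural homomorphism. The manifold $G^{\CC}$ is Stein \cite{MM}.

We identify holomorphic vector fields with real vector fields whose local flows are holomorphic, so that multiplication by $i$ becomes the complex structure $J$. Each $\xi\in\fg$ defines such a field $\xi_X$ on $X$, and we put $(\xi+i\eta)_X:=\xi_X+J\eta_X$. Then
$$
\fq:=\{\zeta\in\fg^{\CC}:\zeta_X(o)=0\}
$$
is a complex subalgebra, and $\fg+\fq=\fg^{\CC}$ by transitivity. Let $Q\subset G^{\CC}$ be the connected Lie subgroup, not necessarily closed, with Lie algebra $\fq$. For $\zeta\in\fg^{\CC}$ we write $\zeta^{\ell}$ and $\zeta^{r}$ for the fields on $G^{\CC}$ that generate left and right multiplication by $\exp(t\zeta)$. The same symbols denote their lifts to any Riemann domain over $G^{\CC}$.

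We begin by spreading a bundle over $X$ over the group $G^{\CC}$, using the graph construction of Palais \cite{Pa}. The fields $(\zeta_X,\zeta^{\ell})$ span an involutive holomorphic distribution on $X\times G^{\CC}$. Let $\Lambda$ be its leaf through $(o,1)$. The projection $\Lambda\to G^{\CC}$ is locally biholomorphic, and the projection $p:\Lambda\to X$ is a holomorphic submersion.

The diagonal action of $G$ preserves each leaf, and right translations of $G^{\CC}$ permute the leaves. Moreover, $\Lambda$ contains the points $(o,b)$ for $b\in Q$, because the curves $(o,\exp(t\zeta))$ with $\zeta\in\fq$ are tangent to the distribution. It also contains $(o,\iota(h))=h(o,1)$ for $h\in H$. Hence right translations by $Q$ and by $\iota(H)$ preserve $\Lambda$, and they leave $p$ invariant. The $Q$-orbits are open in the fibres of $p$ for reasons of dimension. So the orbits of $G\times Q$ are open, and $G\times Q$ is transitive on $\Lambda$.

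Let $\pr:E\to G^{\CC}$ be the envelope of holomorphy of $\Lambda$, with the canonical map $\alpha:\Lambda\to E$, and put $e_0:=\alpha(o,1)$. By (E2), the left action of $G$ and the right translations by $Q$ and $\iota(H)$ extend to $E$. They cover the corresponding translations of $G^{\CC}$. In particular, the fields $\xi^{\ell}$, $\xi\in\fg$, and $\zeta^r$, $\zeta\in\fq$, are complete on $E$.

We will use two observations repeatedly. First, two automorphisms of $E$ that cover the same translation and agree at one point are equal. Secondly, every $G$-orbit in $E$ contains a piece that in suitable holomorphic coordinates is an open subset of $\RR^k\subset\CC^k$. Hence it is not pluripolar, and it is a set of uniqueness for holomorphic functions.

Part (i) of the next lemma is due to Forstneri\v c \cite{F}, and part (ii) is a form of the classical theorem of Hartogs on radii of convergence. We include the short proof.

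\begin{lemma}\label{exit}\sl
Let $V$ be a holomorphic vector field on a connected Stein manifold $E$.

\smallskip
\noindent (i) Suppose that $V$ is complete in real time. Let $a(e)\in(0,\infty]$ be the supremum of the positive times for which the integral curve of $JV$ through $e$ exists. Then $-a$ is plurisubharmonic or identically $-\infty$.

\smallskip
\noindent (ii) Let $R(e)\in(0,\infty]$ be the radius of the largest disc about $0$ on which the complex integral curve of $V$ through $e$ is defined. Then $-\log R$ is plurisubharmonic or identically $-\infty$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{exit}:} Both $a$ and $R$ are lower semicontinuous. Denote the complex flow of $V$ by $\varphi_w$, and let $f$ be a holomorphic map from a neighbourhood of the closed unit disc $\overline\Delta$ to $E$.

In case (i), $\varphi_w(e)$ is defined for $0\le\mathrm{Im}\,w<a(e)$. Let $h$ be a polynomial with $0<\mathrm{Im}\,h<a\circ f$ on $\partial\Delta$. Let $s_0$ be the supremum of those $s\in[0,1]$ for which
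\begin{equation}\label{ineq}
s\,\mathrm{Im}\,h<a\circ f\quad\hbox{on }\overline\Delta.
\end{equation}
For $s<s_0$ the discs $z\mapsto\varphi_{sh(z)}(f(z))$ are holomorphic. Their boundaries lie in the compact set
$$
\{\varphi_{sh(z)}(f(z)):z\in\partial\Delta,\ 0\le s\le1\},
$$
so the discs lie in its holomorphically convex hull, which is compact. An integral curve that stays in a compact set can be prolonged. Hence (\ref{ineq}) holds for $s=s_0$ and, by semicontinuity, for slightly larger $s$. It follows that $s_0=1$ and $\mathrm{Im}\,h(0)<a(f(0))$. On $\partial\Delta$ the function $a\circ f$ is an increasing limit of positive continuous functions, and these are uniform limits of imaginary parts of polynomials. So $a(f(0))$ is at least the mean of $a\circ f$ over $\partial\Delta$.

In case (ii), take a polynomial $h$ with $|e^h|<R\circ f$ on $\partial\Delta$. The same argument, applied to the discs $z\mapsto\varphi_{w\exp h(z)}(f(z))$ with $|w|\le s$, gives $|e^{h(0)}|<R(f(0))$.\qed

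We now define the subalgebra on which the proof rests:
$$
\fp:=\{\zeta\in\fg^{\CC}:\zeta^r\hbox{ is complete in complex time on }E\}.
$$
It contains $\fq$ and is stable under complex scalars. By a theorem of Palais \cite[Ch.~IV]{Pa}, a finite-dimensional Lie algebra of vector fields that is generated by complete fields consists of complete fields and integrates to a group action. Hence $\fp$ is a complex subalgebra, and the simply connected group $\widetilde P$ with Lie algebra $\fp$ acts holomorphically on $E$ from the right. This action commutes with $G$ and with all the fields $\zeta^{\ell}$.

An element of $\widetilde P$ that fixes a point of $E$ covers the identity of $G^{\CC}$, and so acts trivially. Dividing by the discrete kernel, we obtain a connected complex Lie group $P$ that acts freely on $E$. The set
$$
U:=Ge_0P
$$
is open in $E$, because $\fg+\fp=\fg^{\CC}$, and it contains $\alpha(\Lambda)$.

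\begin{lemma}\label{onepoint}\sl
Let $\zeta\in\fg^{\CC}$. If the curve $\CC\ni w\mapsto\exp(w\zeta)$ lifts to $E$ through $e_0$, then $\zeta\in\fp$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{onepoint}:} Let $R$ be the function of Lemma~\ref{exit}(ii) for the field $\zeta^r$. It is $G$-invariant, since $G$ preserves $\zeta^r$, and $R(e_0)=\infty$. Thus $-\log R=-\infty$ on the non-pluripolar set $Ge_0$, and so $R\equiv\infty$.\qed

\begin{lemma}\label{selfnorm}\sl
The subalgebra $\fp$ is its own normaliser in $\fg^{\CC}$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{selfnorm}:} Suppose that $[\zeta,\fp]\subset\fp$. Let $T(e)\in(0,\infty]$ be the supremum of the positive real times for which the integral curve $\gamma(t)$ of $\zeta^r$ through $e$ exists. The function $T$ is $G$-invariant.

Let $\theta_t$ be the automorphism of $\widetilde P$ induced by $\Ad(\exp(-t\zeta))$. For $b\in\widetilde P$, projection to $G^{\CC}$ shows that $t\mapsto\gamma(t)\theta_t(b)$ is the integral curve of $\zeta^r$ through $eb$. Hence $T$ is also $P$-invariant, and therefore constant on the open set $U$. Since $T(\gamma(t))=T(e)-t$, the constant is $\infty$.

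The same applies to every complex multiple of $\zeta$. So the curve $\exp(w\zeta)$ lifts through $e_0$ along every ray from $0$, and hence over all of $\CC$. By Lemma~\ref{onepoint}, $\zeta\in\fp$.\qed

Put
$$
N:=\{\gamma\in G^{\CC}:\Ad(\gamma)\fp=\fp\},\qquad G_1:=\iota^{-1}(N),\qquad D:=G/G_1.
$$
By Lemma~\ref{selfnorm}, $N$ is a closed complex subgroup with Lie algebra $\fp$. The group $G_1$ is closed and has Lie algebra $\fg\cap\fp$. We identify $D$ with the open $G$-orbit of the base point in $G^{\CC}/N$, so that $D$ is a homogeneous complex manifold.

For $h\in H$, right translation by $\iota(h)$ lifts to an automorphism of $E$, which permutes the complete fields $\zeta^r$. Hence $H\subset G_1$. Finally, the map
$$
\tau:U\to D,\qquad \tau(e):=\pr(e)N,
$$
is a $G$-equivariant, $P$-invariant holomorphic submersion.

\begin{proposition}\label{hyp}\sl
The manifold $D$ is biholomorphic to a bounded homogeneous domain, and $G_1$ is connected.
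\end{proposition}

\noindent{\bf Proof of Proposition \ref{hyp}:} Let $G_1^0$ be the identity component of $G_1$. We work on the covering $\widetilde D:=G/G_1^0$ of $D$, with base point $y_0$. For $\xi\in\fg\cap\fp$ the curves $\exp(t\xi)e_0$ and $e_0\exp(t\xi)$ have the same projection to $G^{\CC}$, so they coincide. Therefore
\begin{equation}\label{inside}
G_1^0e_0\subset e_0P.
\end{equation}

For $\xi\in\fg$, let $a_\xi$ be the function of Lemma~\ref{exit}(i) for the field $\xi^{\ell}$ on $E$. It is $P$-invariant, so by (\ref{inside}) the formula
$$
A_\xi(gy_0):=a_\xi(ge_0)
$$
defines a function on $\widetilde D$. Near any point $ge_0$, the function $a_\xi$ is the composition of $A_\xi$ with the local lift of the submersion $\tau$ that sends $ge_0$ to $gy_0$. Hence $\exp(-A_\xi)$ is a plurisubharmonic function on $\widetilde D$ with values in $[0,1)$.

Let $\mathcal S$ be the set of smooth bounded plurisubharmonic functions on $\widetilde D$. Let $\mathcal K_y\subset T_y\widetilde D$ be the common kernel of the forms $dd^cu$, $u\in\mathcal S$. As these forms are semi-positive, $\mathcal K_y$ is the set of vectors on which all their Levi forms vanish. The spaces $\mathcal K_y$ are complex and are permuted by $G$, so they form a smooth subbundle $\mathcal K$. It is involutive because the forms $dd^cu$ are closed. Its leaves are immersed complex submanifolds.

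We claim that every bounded plurisubharmonic function $u$ on $\widetilde D$ is constant on these leaves. If $u\in\mathcal S$, then $e^u\in\mathcal S$, and the Levi form of $e^u$ dominates $e^u|\partial u|^2$. So $du$ vanishes on $\mathcal K$. In general, set
$$
u_k(y):=\int_G\chi_k(g)\,u(gy)\,dg,
$$
where $\chi_k\ge0$ is an approximate identity obtained by rescaling a fixed smooth bump function in exponential coordinates. Then $u_k\in\mathcal S$, since $G$ is transitive. Every point is a Lebesgue point of $u$, by upper semicontinuity and the sub-mean value inequality. Hence $u_k\to u$ pointwise, and the claim follows.

Next we show that $\mathcal K=0$. Let $v\in\mathcal K_{y_0}$, and choose $\xi\in\fg$ whose field $\xi_{\widetilde D}$ takes the value $v$ at $y_0$. As $\mathcal K$ is $G$-invariant, the curve $\exp(t\xi)y_0$ is tangent to $\mathcal K$, so it lies in the leaf $L$ through $y_0$. Hence $\exp(t\xi)$ preserves $L$. Thus $\xi_{\widetilde D}$ is tangent to $L$, and so is $J\xi_{\widetilde D}$, because $L$ is complex.

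By the claim, $A_\xi$ is constant on the integral curve of $J\xi_{\widetilde D}$ through $y_0$ for small times. This curve is the image of the integral curve of $J\xi^{\ell}$ through $e_0$, along which $a_\xi$ equals $a_\xi(e_0)-t$. Consequently $a_\xi(e_0)=\infty$, and in the same way $a_{-\xi}(e_0)=\infty$. Since $\xi^{\ell}$ is complete in real time, the entire curve $\exp(w\xi)$ lifts through $e_0$. Lemma~\ref{onepoint} now gives $\xi\in\fg\cap\fp$, that is, $v=0$.

It follows that a suitable finite sum of elements of $\mathcal S$ is strictly plurisubharmonic near $y_0$. By a theorem of Sibony \cite{S}, if a complex manifold carries a smooth bounded plurisubharmonic function that is strictly plurisubharmonic near a point, then its Kobayashi--Royden metric is bounded below by a Hermitian metric near that point. By homogeneity this holds near every point of $\widetilde D$. So $\widetilde D$ is Kobayashi-hyperbolic, and so is the manifold $D$ that it covers.

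Nakajima's theorem \cite{N} states that a connected homogeneous hyperbolic manifold is biholomorphic to a homogeneous Siegel domain, hence to a bounded homogeneous domain. Siegel domains are convex, so $D$ is Stein and contractible. In particular $G_1$ is connected.

The proposition is proved.\qed

We can now construct the product. By (\ref{inside}) and Proposition~\ref{hyp}, the equation
$$
ge_0=e_0\rho(g)
$$
defines a homomorphism $\rho:G_1\to P$. The fibre of $\tau$ over the base point is $G_1e_0P=e_0P$, so every fibre of $\tau$ is a single free $P$-orbit. As a submersion, $\tau$ has local holomorphic sections, and therefore it is a holomorphic principal $P$-bundle. Its base is Stein and contractible, so by Grauert's theorem \cite{Gr} it is holomorphically trivial: $U\cong D\times P$. Since $G$ commutes with $P$, it acts by $g(t,b)=(gt,c(g,t)b)$, with $c(g,t)$ holomorphic in $t$.

Let $Q_P\subset P$ be the connected subgroup with Lie algebra $\fq$. Let $M$ be any closed complex subgroup of $P$ that contains $Q_P$ and $\rho(H)$. Then $U/M=D\times(P/M)$ carries an action of the form (\ref{action}), and
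$$
\Phi:X\to U/M,\qquad \Phi(go):=ge_0M,
$$
is well defined and equivariant. Since $G\times Q$ is transitive on $\Lambda$, the map $\Phi\circ p$ is the composition of $\alpha$ with the projection $U\to U/M$. Hence $\Phi$ is a holomorphic submersion. Its first component is onto $D$ by equivariance. Pull-back by $\Phi$ is injective on holomorphic functions and on meromorphic maps, because $\Phi$ is open and $U/M$ is connected.

Let $f$ be a holomorphic function on $X$, or a meromorphic map from $X$ to a compact K\"ahler manifold $W$. By the definition of $E$, or by (E3), $f\circ p$ extends to a function or map $F$ on $E$. Consider
$$
M_f:=\{b\in P:F(\,\cdot\,b)=F\}.
$$
This is a closed complex subgroup of $P$. Indeed, it is the intersection, over all points $(e,w)$ of the graph of $F$, of the analytic sets $\{b:(eb,w)\hbox{ lies in the graph}\}$.

The group $M_f$ contains $Q_P$, because $p$ is $Q$-invariant. It also contains $\rho(h)$ for every $h\in H$. To see this, note that the extension to $E$ of right translation by $\iota(h)$ preserves $F$ and sends $e_0$ to $he_0=e_0\rho(h)$. It covers the same translation as $\rho(h)$, so it coincides with the action of $\rho(h)$.

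If $M\subset M_f$, then $F|_U$ descends to $U/M$, and $f$ is the pull-back of the resulting map. Taking for $M$ the smallest closed complex subgroup that contains $Q_P$ and $\rho(H)$, we obtain (i) and (ii).

For the last assertion, take instead $M:=\bigcap_{f\in\OO(X)}M_f$. Then (i) still holds. Points of $U/M$ in different fibres over $D$ are separated by the coordinates of $D$. Suppose that $e\in U$ and $b\in P$ satisfy $F(eb)=F(e)$ for all extensions $F$ of functions in $\OO(X)$. This family of functions is $G$-invariant, so $F(\,\cdot\,b)-F$ vanishes on $Ge$, and hence identically. Thus $b\in M$, and $U/M$ is holomorphically separable.

Theorem \ref{general} is proved.\qed

\section{Consequences and Examples}\label{cons}

We first identify the bounded factor intrinsically.

\begin{corollary}\label{bounded}\sl
In Theorem~\ref{general}, every bounded holomorphic function on $X$ is the pull-back by $\pi$ of a bounded holomorphic function on $D$. If $X$ is a homogeneous domain, then:

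\smallskip
\noindent (i) the manifolds $D$ and $\overline Z$ of Theorem~\ref{domains} are biholomorphic invariants of $X$;

\smallskip
\noindent (ii) $X$ has a bounded realisation if and only if its envelope contains no non-constant entire curve;

\smallskip
\noindent (iii) $X$ has no non-constant bounded holomorphic functions if and only if a complex Lie group acts holomorphically on its envelope with an open orbit.
\end{corollary}

\noindent{\bf Proof of Corollary \ref{bounded}:} If $f\in\OO(X)$ omits a value $\lambda$, then $1/(f-\lambda)$ also comes from $D\times Z$, so the extension of $f$ omits $\lambda$. Thus bounded functions have bounded extensions. By Liouville's theorem these are constant on the orbits of complex one-parameter subgroups of $P$, hence on the fibres over $D$.

The fibres of $D\times\overline Z\to D$ are therefore the common level sets of the bounded holomorphic functions on the envelope. Biholomorphisms extend to envelopes, and (i) follows. Each of the conditions in (ii) says that $Z$ is a point, and each of those in (iii) says that $D$ is a point.\qed

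\begin{remark}\rm
By Corollary~\ref{bounded}, every holomorphic map from $X$ to a bounded domain factors through $\pi$. So $D$ is the largest equivariant holomorphic quotient of $X$ that is a bounded homogeneous domain. The subalgebra $\fp$, which was defined by means of an envelope, is thus the smallest subalgebra containing $\fq$ that arises from such a quotient. In particular, the complex flows along which all holomorphic functions extend can be read off from the bounded quotients of $X$.
\end{remark}

We now return to the tube domains of \cite{EI}. Let $\Omega\subset\RR^n$ be affinely homogeneous, and write its convex hull as $\Omega_0\times\RR^k$, where $\Omega_0$ contains no line. By Bochner's theorem, the envelope of the tube over $\Omega$ is the tube over this hull. So $D$ is the tube over $\Omega_0$ and $Z=\overline Z=\CC^k$. For the domains of \cite{EI}, which lie on either side of
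$$
x_4=x_1x_2+x_3^2+x_1^2x_3+\lambda x_1^4,\qquad\lambda\in\RR,
$$
the convex hull is $\RR^4$. Hence $D$ is a point and $Z=\CC^4$.

The domain $X$ itself need not split. Consider the tube over
$$
\Omega:=\{x\in\RR^3:x_1>0,\ x_2+x_1x_3>0\}.
$$
The base is homogeneous under the linear maps
$$
x\mapsto(\lambda x_1,\mu x_2,\mu x_3/\lambda),\qquad x\mapsto(x_1,x_2-sx_1,x_3+s),
$$
where $\lambda,\mu>0$ and $s\in\RR$. Its convex hull is $\{x_1>0\}$. Thus $D$ is a half-plane and $Z=\CC^2$. Each fibre of $\pi:X\to D$ is the product of a half-plane and $\CC$. Since $\Omega$ is not convex, $X$ is not Stein, so it is not the product of $D$ and a fibre. Observe also that the fibres carry non-constant bounded holomorphic functions, although every holomorphic function on $X$ extends over their complements in $\CC^2$. The example $X=\CC^n\setminus\{0\}$, $n\ge2$, shows that $\overline Z$ can be larger than $Z$.

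Part (ii) of Theorem~\ref{general} is of interest when there are few holomorphic functions. Let $X$ be an open orbit of a real form of a complex semisimple group in a flag manifold $G^{\CC}/Q$. Then $N$ is parabolic and $N/Q$ is simply connected. Hence $Q_P$ is the full preimage of $Q$ in $P$, and $D\times Z$ is the preimage of $D$ under $G^{\CC}/Q\to G^{\CC}/N$. Every meromorphic map from $X$ to a compact K\"ahler manifold extends to this preimage. In particular, it extends to the whole flag manifold if $X$ has no non-constant bounded holomorphic functions. For meromorphic functions this last statement is closely related to the pseudoconcavity theorem of \cite{HHL}.

Finally, we consider the Kobayashi pseudodistance, whose degeneracy on homogeneous manifolds was studied in \cite{G1} and \cite{W1}. On the envelope $D\times\overline Z$ it is the pull-back of the Kobayashi distance of $D$, since $\overline Z$ has a dense orbit of a complex Lie group. For $X$ itself we have the following partial result.

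\begin{proposition}\label{kob}\sl
Let $X\subset D\times Z$ be a homogeneous domain of dimension $n$, as in Theorem~\ref{domains}. Suppose that $(D\times Z)\setminus X$ has $(2n-1)$-dimensional Hausdorff measure zero. Then two points of $X$ are at Kobayashi pseudodistance zero if and only if they have the same image in $D$.
\end{proposition}

\noindent{\bf Proof of Proposition \ref{kob}:} Necessity holds because $D$ is hyperbolic. For sufficiency, let $m:=\dim Z>0$. Identify $Z$ with the fibre over the base point of $D$, and put $\Sigma:=Z\setminus X$. The group $G_1$ acts on $Z$ through $P$ and is transitive on $Z\setminus\Sigma$. All fibres over $D$ are equivalent under $G$, so slicing shows that $\Sigma$ has $(2m-1)$-dimensional measure zero.

Fix $\xi\in\fg\cap\fp$. The union of the sets $\exp(it\xi)\Sigma$, $t\in\RR$, is a smooth image of $\RR\times\Sigma$, so it is a null set in $Z$. Since $\Sigma$ is invariant under $\exp(\RR\xi)$, for almost every $z\in Z$ the entire curve $\exp(\CC\xi)z$ lies in $X$. By continuity of the pseudodistance, $z$ and $\exp(\xi)z$ are at pseudodistance zero for all $z\in Z\setminus\Sigma$. The elements $\exp(\xi)$ generate the connected group $G_1$, and the proposition follows.\qed

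We have not been able to decide whether the conclusion of Proposition~\ref{kob} holds for all homogeneous domains. The difficulty is that the complex flows supplied by Theorem~\ref{general} may leave $X$ through a real hypersurface of its boundary.

\end{document}
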